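\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{itemsep=2pt,topsep=3pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\poly}{\operatorname{poly}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\tO}{\widetilde O}
\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1}}

\title{Deterministic Hypergraph Maximal Independent Set\\ in Linear Work and Polylogarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
One greedy pass finds a maximal independent set (MIS) of a hypergraph, or equivalently a minimal hitting set. Karp and Ramachandran asked in 1990 whether this can be done in polylogarithmic parallel time. For general hypergraphs of size $N$, the best known deterministic algorithm, due to Harris [SODA'18], has depth $\exp(O(\log N/\log\log N))$ and polynomial work. For graphs, Ghaffari and Jiang, and independently Hutton and Melrod, recently obtained deterministic algorithms with linear work and polylogarithmic depth.

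We give a deterministic algorithm that computes an MIS of \emph{every} hypergraph in $O(N)$ work and $\poly(\log N)$ depth. Hence the problem is in NC, and it can be solved there with optimal work. The method also gives a deterministic $\poly(\log N)$-round algorithm in the CONGEST model. The main idea is to measure progress by fractional packings of the edges at logarithmically many scales. Under this measure the shrinking of edges, which was the obstacle in earlier analyses, is what drives the algorithm forward.
\end{abstract}

\thispagestyle{empty}
\newpage
\tableofcontents
\thispagestyle{empty}
\newpage
\setcounter{page}{1}

\section{Introduction}

\subsection{Context}

\paragraph{State of the Art.}
A set of vertices of a hypergraph $H=(V,E)$ is \emph{independent} if it contains no edge. It is a \emph{maximal independent set} (MIS) if, in addition, no vertex can be added to it. We write $n=|V|$ and $m=|E|$, and $N=n+\sum_{e\in E}|e|$ for the size of the input. Sequentially, the greedy algorithm finds an MIS in $O(N)$ time.

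For graphs, this problem has shaped the study of parallel derandomization. It was placed in NC by Karp and Wigderson~\cite{KW85}, with simpler algorithms following in~\cite{Lub86,ABI86}. The work was later reduced to $N\poly(\log N)$, for instance by Luby~\cite{Lub93}, and then to $N\poly(\log\log N)$ by Ghaffari and Grunau~\cite{GG25}. Ghaffari and Jiang~\cite{GJ26} and Hutton and Melrod~\cite{HM26} finally reached $O(N)$.

For hypergraphs, even the first of these steps was missing. Karp and Ramachandran~\cite{KR90} posed the problem in their survey of parallel algorithms. Karp, Upfal, and Wigderson~\cite{KUW88} gave a randomized algorithm of depth roughly $\sqrt n$. Polylogarithmic depth was obtained in special cases, including edges of size at most three~\cite{BL90,DKK92} and, with randomization, edges of constant size~\cite{Kel92} and linear hypergraphs~\cite{LS97}. For edges of size at most $d$, Harris~\cite{Har18} gave a deterministic algorithm with polynomial work and depth $(\log n)^{2^{d+3}+O(1)}$. Combining it with a sampling strategy of Bercea, Goyal, Harris, and Srinivasan~\cite{BGHS14}, he obtained depth
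\[
\exp\left(O\left(\frac{\log (mn)}{\log\log (mn)}\right)\right)
\]
for general hypergraphs. We know of no better deterministic bound.

\paragraph{Parallel model, work, and work-efficiency.}
The \emph{work} of a parallel algorithm counts all of its operations. Its \emph{depth} is its running time when processors are unlimited. With $p$ processors, work $W$ and depth $D$ translate to time about $W/p+D$. A problem is in NC if it has a deterministic algorithm with polynomial work and polylogarithmic depth. An algorithm is \emph{work-efficient} if its work is within a constant factor of the best sequential running time, which here is $O(N)$.

\subsection{Our Results}

We show that hypergraph MIS is in NC, by a work-efficient algorithm. There is no restriction on the sizes of the edges, their number, or how they intersect. The exponents of our polylogarithmic bounds are absolute constants. They are large, and we have not tried to optimize them.

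\paragraph{Maximal Independent Set.}
The main result is the following. Theorem~\ref{thm:main} restates it with the machine model and the input format.

\begin{theorem}[\textbf{Hypergraph MIS Algorithm}]\label{thmI:main}
An MIS of any hypergraph of size $N$ can be computed deterministically in $O(N)$ work and $\poly(\log N)$ depth.
\end{theorem}

The MIS theorems of \cite{GJ26,HM26} are the case in which all edges have two vertices.

\paragraph{Minimal Hitting Set and Minimal Set Cover.}
A set meets every edge exactly when its complement is independent. This gives the next result, proved as Corollary~\ref{cor:hitting}.

\begin{theorem}[\textbf{Minimal Hitting Set Algorithm}]
Any hitting set of a set system of size $N$ can be pruned to an inclusion-minimal hitting set deterministically, in $O(N)$ work and $\poly(\log N)$ depth. The same holds for set covers.
\end{theorem}

\paragraph{Distributed MIS.}
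Kutten, Nanongkai, Pandurangan, and Robinson~\cite{KNPR14}, and later Kuhn and Zheng~\cite{KZ18}, asked whether hypergraph MIS can be solved in polylogarithmically many rounds with small messages. Kuhn and Zheng gave a randomized algorithm for linear hypergraphs. We answer the question for all hypergraphs and without randomness; see Theorem~\ref{thm:congest}.

\begin{theorem}[\textbf{Distributed Hypergraph MIS Algorithm}]
An MIS of any hypergraph of size $N$ can be computed deterministically in $\poly(\log N)$ rounds of the CONGEST model on its incidence graph.
\end{theorem}

\subsection{Methods}

\paragraph{Classic work--marking and edge migration.}
The algorithm of Beame and Luby~\cite{BL90} grows an independent set $I$ by marking random vertices and keeping those that cause no conflict. The marking probability is limited by the largest normalized codegree of a vertex set, so the analysis must show that codegrees fall. However, as $I$ grows, each edge $e$ shrinks to $e\setminus I$, and this \emph{migration} creates new small edges and raises codegrees. The analyses in \cite{Kel92,Har18} bound migration one edge size at a time. The losses compound, which explains the exponent $2^{d+3}$ above.

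\paragraph{Our algorithm--migration as progress.}
We make no attempt to reduce codegrees. Instead, we make the remaining hypergraph \emph{more} constrained, in a sense that cannot go on for long. For a scale $q\in(0,1]$, consider the fractional packing problem
\begin{equation}\label{eq:lp}
\max \sum_{e} y_e\qquad\text{subject to}\qquad y\ge0,\qquad \sum_{e\supseteq Y}y_e\le q^{|Y|-1}\quad\text{for all }\emptyset\ne Y\subseteq V\setminus I .
\end{equation}
Its value is at most $n$, and it never decreases when $I$ grows. A dual solution assigns prices to the sets $Y$ so that the subsets of each $e\setminus I$ have total price at least $1$. Call a vertex \emph{heavy} at scale $q$ if its own price is substantial. The algorithm rests on three facts.

\begin{enumerate}[label=(\arabic*)]
\item \emph{Vertices that are not heavy can be sampled.} Sample them at rate $q/\poly(\log N)$. An edge inside the sample must be paid for by sets $Y$ with $|Y|\ge2$, and little of their price survives the sampling. So a few deletions make the sample safe to add to $I$.
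\item \emph{Adding heavy vertices to $I$ improves the packing.} When a heavy vertex $u$ joins $I$, its price disappears. The edges through $u$ become underpriced, and their weight can be raised by about $1/q$ in total, up to polylogarithmic factors.
\item \emph{At scales well below $1/n$, only blocked vertices are heavy.} Here $v$ is blocked if $e\setminus I=\{v\}$ for some edge $e$. For any other vertex, the constraints on pairs already keep its load small.
\end{enumerate}

Keep one packing for each scale $q=1,\frac12,\frac14,\dots$, and suppose that half of the vertices are still undecided. If many of them are not heavy at scale $1$, then (1) adds $n/\poly(\log N)$ vertices to $I$. Otherwise, by (3), there is a scale $q$ such that many vertices are heavy at $q$ but not at $q/2$. By (1) we can add $qn/\poly(\log N)$ of them to $I$. By (2) the packing at scale $q$ then gains $n/\poly(\log N)$. Since $|I|$ and all packing values are at most $n$, half of the vertices are decided after $\poly(\log N)$ iterations.

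For (2) we need prices that react smoothly to small changes of $y$. We therefore replace the constraints of \eqref{eq:lp} by a polynomial penalty, and adjust the weights by multiplicative steps in the style of positive LP solvers~\cite{LN93,AK08}. Constraints like those in \eqref{eq:lp} are familiar in combinatorics as \emph{spread} conditions, dual to Talagrand's fractional covers~\cite{Tal10,FKNP21}. Related covers appear in the container method~\cite{CS24}. We use no theorem from these works.

\paragraph{Gradual thinning.}
Everything we require of a sample is expressed by one polynomial of degree $O(\log N)$ with nonnegative coefficients. We find a good sample deterministically by discarding a small fraction of the candidates at a time, so that each step needs only a bound on pairwise collisions. This follows the gradual rounding approach of \cite{GG25,GJ26}, and especially the use of many small pairwise independent steps by Ghaffari, Grunau, and Rozho\v{n}~\cite{GGR23}.

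\paragraph{From polynomial to linear work.}
An edge $e$ takes part in about $2^{|e|}$ constraints of \eqref{eq:lp}. But it lies in a random half of the vertices with probability only $2^{-|e|}$, so on a suitable constant fraction of the vertices the program has $O(m)$ nonzero entries. This refines the dimension reduction of~\cite{BGHS14} and gives $N\poly(\log N)$ work. To remove the last factor, we extend to hypergraphs the sparse partition scheme of Hutton and Melrod~\cite{HM26}, a close relative of the linear-work defective coloring of~\cite{GJ26}.

\section{Preliminaries}

\subsection{PRAM Model and Setting}

\paragraph{Model.}
We use the COMMON CRCW PRAM, in which processors writing to the same cell must write the same value. Words have $\Theta(\log N)$ bits and support the usual arithmetic and bitwise operations.

\paragraph{Hypergraph notations.}
Edges are nonempty sets, and repeated edges are allowed. The \emph{size} of $(V,E)$ is $|V|+\sum_{e\in E}|e|$. For $W\subseteq V$, the hypergraph $H[W]$ consists of $W$ and the edges contained in $W$. The letters $n$ and $m$ refer to the hypergraph under discussion, whereas $N$ is always the size of the original input. All hypergraphs that we build have size at most $N$. We write $\tO(x)$ for $x\cdot\poly(\log N)$, and we fix
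\[
r:=\lceil\log_2N\rceil+10 .
\]
Thus $r\ge10$ and $2^r\ge 1024N$.

\paragraph{Representation format.}
The input vertices are $0,\dots,n-1$. The edges are stored one after another, each as a list of distinct vertices. Vertices keep their identifiers in all subproblems, so an identifier always fits in $r$ bits.

\subsection{Basic Tools}

We freely use segmented prefix sums and array compaction, which take linear work and logarithmic depth. General sorting takes $\tO(\ell)$ work and $\poly(\log N)$ depth on $\ell\le\poly(N)$ items~\cite{Col88}. We also use the standard fact that $\ell$ items with keys in $\{0,\dots,K-1\}$ can be sorted stably in $O(\ell+K)$ work and $O(K+\log \ell)$ depth; see, e.g., \cite[Lemma 2.1]{HM26}.

\begin{definition}[Blocked and free vertices]
Let $I$ be an independent set. A vertex $v\notin I$ is \emph{blocked} if $e\setminus I=\{v\}$ for some edge $e$, and \emph{free} otherwise.
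\end{definition}

An independent set is maximal exactly when it leaves no free vertex.

\begin{observation}[Residual hypergraph]\label{obs:residual}
Let $I$ be independent in $H$, and let $F$ be its set of free vertices. Let $H'$ have vertex set $F$ and an edge $e\setminus I$ for each edge $e\subseteq I\cup F$ of $H$. If $I'$ is an MIS of $H'$, then $I\cup I'$ is an MIS of $H$.
\end{observation}

\begin{proof}
An edge $e\subseteq I\cup I'$ would give an edge $e\setminus I\subseteq I'$ of $H'$, so $I\cup I'$ is independent. A vertex outside $I\cup F$ is already blocked by $I$. A vertex $v\in F\setminus I'$ satisfies $(e\setminus I)\setminus I'=\{v\}$ for some edge $e$, because $I'$ is maximal in $H'$.
\end{proof}

\section{Gradual Thinning}\label{sec:thinning}

\subsection{Definition and Results}

\begin{definition}[Cost polynomial]
A \emph{cost polynomial} on a vertex set $U$ is a multilinear polynomial $Q$ in variables $(x_u)_{u\in U}$, with nonnegative coefficients and degree at most $r$. For a number $x$ and a set $W\subseteq U$, let $Q(x;W)$ be its value when $x_u=x$ for $u\in W$ and $x_u=0$ otherwise.
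\end{definition}

If $S$ contains each vertex of $U$ independently with probability $\delta$, then $|S|-Q(1;S)$ has expectation $\delta|U|-Q(\delta;U)$. The next lemma nearly matches this deterministically.

\begin{lemma}[Thinning]\label{lem:thinning}
Let $Q$ be a cost polynomial on $U\neq\emptyset$, and let $2^{-4r}\le\delta\le\frac12$. We can deterministically compute $S\subseteq U$ with
\[
|S|-Q(1;S)\ \ge\ \tfrac12\,\delta|U|-2\,Q(\delta;U).
\]
The algorithm evaluates $\poly(r)$ values $Q(x;W)$, where $x$ is a rational number of $\poly(r)$ bits. Apart from these evaluations, it uses $\tO(|U|)$ work and $\poly(\log N)$ depth.
\end{lemma}

\subsection{The Thinning Steps}

\begin{proof}[Proof of Lemma~\ref{lem:thinning}]
Take a prime $p\in[16r^4,32r^4]$ and put $\rho:=1+r^3/p^2$. Let $J$ be the least integer with $(1-1/p)^J\le\delta$. Since $(1-1/p)^p\le\frac12$, we have $J\le4rp$, and so $\rho^J\le\exp(4r^4/p)\le2$. Put $s_j:=(1-1/p)^{J-j}$ for $0\le j\le J$. Then $\delta/2\le s_0\le\delta$ and $s_J=1$.

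\paragraph{One step.}
For $u\in U$, let $f_u$ be the polynomial over $\mathbb F_p$ of degree less than $r$ whose coefficients are the bits of $u$. For $W\subseteq U$ and $a,c\in\mathbb F_p$, let
\[
W_{a,c}:=\{u\in W: f_u(a)\ne c\}.
\]
Choose $(a,c)$ uniformly at random. A given vertex is removed with probability exactly $1/p$. Two distinct vertices are both removed with probability at most $r/p^2$, since their polynomials agree at fewer than $r$ points. By the Bonferroni inequality, every $Y\subseteq W$ of size $h\le r$ satisfies
\[
\Pr[Y\subseteq W_{a,c}]\ \le\ 1-\frac hp+\binom h2\frac r{p^2}\ \le\ \Bigl(1-\frac1p\Bigr)^h+\frac{r^3}{2p^2}\ \le\ \rho\Bigl(1-\frac1p\Bigr)^h .
\]
The last step uses $(1-1/p)^h\ge\frac12$. As $s_{j+1}(1-1/p)=s_j$ and the coefficients of $Q$ are nonnegative, we get
\[
\mathbb E\bigl[s_{j+1}|W_{a,c}|\bigr]=s_j|W|
\qquad\text{and}\qquad
\mathbb E\bigl[Q(s_{j+1};W_{a,c})\bigr]\le\rho\,Q(s_j;W).
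\]

\paragraph{All steps.}
Define $\Psi_j(W):=s_j|W|-\rho^{J-j}Q(s_j;W)$. We have just shown that $\mathbb E[\Psi_{j+1}(W_{a,c})]\ge\Psi_j(W)$. Start from $W=U$. For $j=0,\dots,J-1$, try all $p^2$ pairs $(a,c)$ and replace $W$ by a set $W_{a,c}$ that maximizes $\Psi_{j+1}$. The final set $S$ satisfies
\[
|S|-Q(1;S)=\Psi_J(S)\ge\Psi_0(U)\ge\tfrac12\delta|U|-2Q(\delta;U).
\]
In total we examine $Jp^2=\poly(r)$ sets.
\end{proof}

\subsection{Reducing the Volume}

The \emph{volume} of a hypergraph is $\vol(H):=\sum_{e\in E}2^{|e|}$.

\begin{lemma}[Volume reduction]\label{lem:volume}
Given a hypergraph $H$ of size $s$ with $n$ vertices and $m\ge1$ edges, we can compute $W\subseteq V$ with $|W|\ge n/8$ and $\vol(H[W])\le16m$, in $\tO(s)$ work and $\poly(\log N)$ depth.
\end{lemma}

\begin{proof}
Let $\bar e$ consist of the first $\min(|e|,r)$ vertices of $e$. Apply Lemma~\ref{lem:thinning} with $U=V$, $\delta=\frac12$, and
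\[
Q:=\frac n{16m}\sum_{e\in E}2^{|\bar e|}\prod_{u\in\bar e}x_u .
\]
Each evaluation takes $\tO(s)$ work, and $Q(\frac12;V)=n/16$. The resulting set $W$ has $|W|-Q(1;W)\ge n/8$. Hence $|W|\ge n/8$ and $Q(1;W)\le n$. The latter says that $\sum_{e:\,\bar e\subseteq W}2^{|\bar e|}\le16m$. Since $16m<2^r$, every edge $e\subseteq W$ has $|\bar e|<r$, and so $\bar e=e$. The bound on the volume follows.
\end{proof}

\section{Deciding Half of the Vertices}\label{sec:core}

\subsection{Definition and Results}

This section contains the main argument of the paper.

\begin{theorem}[Halving]\label{thm:halving}
Let $H$ be a hypergraph with $n\ge1$ vertices and $\vol(H)\le16N$. We can deterministically compute an independent set that leaves at most $n/2$ free vertices, in $\tO(n+\vol(H))$ work and $\poly(\log N)$ depth.
\end{theorem}

Fix such an $H$. Since $\vol(H)\le2^r$, every edge has at most $r$ vertices. We use the parameters
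\[
k:=2r,\qquad \alpha:=\frac1{32r},\qquad \beta:=\frac{\alpha}{8k},\qquad \gamma:=\frac\beta r,\qquad \theta:=\frac1{2560\,r^3}.
\]
Because $r\ge10$, we have $2^{-r}\le\alpha$ and $\theta\ge2^{-3r}$. The \emph{scales} are $q_i:=2^{-i}$ for $i=0,1,\dots,r$.

\subsection{Packings and Prices}

\begin{definition}[Load, price, and potential]
Fix an independent set $I$, a scale $q$, and edge weights $y\in\mathbb R_{\ge0}^E$. For nonempty $Y\subseteq V\setminus I$, define the \emph{load} and the \emph{price} of $Y$ by
\[
z(Y):=\frac1{q^{|Y|-1}}\sum_{e\supseteq Y}y_e
\qquad\text{and}\qquad
g(Y):=z(Y)^k .
\]
The \emph{price of an edge} and the \emph{potential} are
\[
P(e):=\sum_{\emptyset\ne Y\subseteq e\setminus I}g(Y)
\qquad\text{and}\qquad
\Phi(I,y):=\sum_{e\in E}y_e-\frac1{k+1}\sum_{\emptyset\ne Y\subseteq V\setminus I}q^{|Y|-1}z(Y)^{k+1}.
\]
We call $y$ a \emph{packing for $I$} if all weights are positive, all loads are at most $1$, and $\Phi(I,y)\ge0$.
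\end{definition}

A \emph{face} is a nonempty subset of some $e\setminus I$. Only faces have nonzero load, and there are at most $\vol(H)\le2^r$ of them. We write $z(v)$ and $g(v)$ for $z(\{v\})$ and $g(\{v\})$, and $Y+u$ for $Y\cup\{u\}$. Note that $z(v)$ is the total weight of the edges through $v$. The quantities belonging to a second weight vector $y'$ are denoted $z'$, $g'$, and $P'$.

\begin{lemma}[Basic properties]\label{lem:basic}
Fix a scale $q$ and an independent set $I$.
\begin{enumerate}[label=(\alph*)]
\item For all $y,y'\ge0$, we have $\Phi(I,y')-\Phi(I,y)\ge\sum_e(y'_e-y_e)(1-P'(e))$.
\item If $y$ is a packing for $I$ and $I'\supseteq I$ is independent, then $y$ is a packing for $I'$ and $\Phi(I',y)\ge\Phi(I,y)$.
\item Let $y$ be a packing for $I$ and let $y'\ge y$. If $P'(e)\le1$ for every edge with $y'_e>y_e$, then $y'$ is a packing for $I$ and $\Phi(I,y')\ge\Phi(I,y)$.
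\item If $y$ is a packing for $I$, then all weights are at most $1$, $\Phi(I,y)\le n$, and
\[
\sum_{\emptyset\ne Y\subseteq V\setminus I}q^{|Y|-1}g(Y)\le5rn .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $\Phi(I,\cdot)$ is concave on nonnegative vectors, and $\partial\Phi/\partial y_e=1-P(e)$. The claim is the tangent inequality at $y'$.

(b) Passing to $I'$ removes the sets that meet $I'\setminus I$ and changes no other load.

(c) If $z'(Y)>z(Y)$, then $Y$ lies in an edge $e$ whose weight grew. Thus $z'(Y)^k\le P'(e)\le1$. So all loads remain at most $1$, and the potential does not decrease by (a).

(d) As $I$ is independent, every edge has a vertex outside $I$. Hence $y_e\le1$ and
\[
\Phi(I,y)\le\sum_ey_e\le\sum_{v\notin I}z(v)\le n .
\]
Since $\Phi(I,y)\ge0$, we also get $\sum_Yq^{|Y|-1}z(Y)^{k+1}\le(k+1)n$. Sets with $z(Y)\ge\frac12$ have $g(Y)\le2z(Y)^{k+1}$, so they contribute at most $2(k+1)n$ to the sum in (d). The remaining faces contribute at most $2^r2^{-k}\le1$. Finally, $(4r+2)n+1\le5rn$.
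\end{proof}

\begin{observation}[Initial packing]\label{obs:initial}
At every scale, the constant vector $y_e=\xi:=2^{-r^2-r}$ is a packing for $I=\emptyset$.
\end{observation}

\begin{proof}
There are at most $2^r$ edges, so each load is at most $2^r\,\xi\,2^{r(r-1)}\le\frac12$. Each edge therefore has price at most $2^{r-k}\le1$. Comparing with the zero vector in Lemma~\ref{lem:basic}(a) shows that the potential is nonnegative.
\end{proof}

\begin{definition}
Let $y$ be a packing for $I$. It is \emph{covering} if $P(e)\ge\frac12$ for every edge. An edge is \emph{expensive} if $P(e)>1+\alpha$. A vertex $v\notin I$ is \emph{heavy} if $g(v)\ge8\alpha=\frac1{4r}$.
\end{definition}

\begin{observation}\label{obs:heavy}
Every heavy vertex $v$ has $z(v)>\frac12$. For a packing at the smallest scale $q_r$, no free vertex is heavy.
\end{observation}

\begin{proof}
The first claim holds because $2^{-k}<8\alpha$. If $v$ is free, then every edge through $v$ has a second vertex outside $I$. At scale $q_r$ this gives
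\[
z(v)\le\sum_{u\notin I,\ u\ne v}q_r\,z(\{u,v\})\le n2^{-r}\le\tfrac12 .\qedhere
\]
\end{proof}

\subsection{Raising and Lowering}

We never compute an optimal packing. The following two operations, both of which keep $I$ fixed, bring us close enough to one.

\begin{lemma}[Raising]\label{lem:raise}
Let $y$ be a packing whose weights are at least $y_{\min}$. Repeat the following step until $y$ is covering: multiply the weight of every edge with $P(e)<\frac12$ by $1+\beta$. Then $y$ remains a packing, the potential does not decrease, and there are at most $\log_{1+\beta}(1/y_{\min})$ steps.
\end{lemma}

\begin{proof}
A step multiplies each price by at most $(1+\beta)^k\le2$. So the raised edges have price at most $1$ afterward, and Lemma~\ref{lem:basic}(c) applies. Prices only grow, so an edge raised in some step was also raised in all earlier steps. Its weight stays at most $1$, which bounds the number of steps.
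\end{proof}

\begin{lemma}[Lowering]\label{lem:lower}
Let $y$ be a packing whose expensive edges have total weight $\mu$. Multiplying their weights by $1-\beta$ gives a packing and increases the potential by at least $\alpha\beta\mu/2$.
\end{lemma}

\begin{proof}
No load increases, and each load keeps at least a $1-\beta$ fraction of its value. So a lowered edge has new price
\[
P'(e)\ge(1-\beta)^k(1+\alpha)\ge(1-\alpha/8)(1+\alpha)\ge1+\alpha/2 .
\]
Now apply Lemma~\ref{lem:basic}(a).
\end{proof}

\subsection{Selection}

\paragraph{Overview.}
We now hold a packing $y^{(i)}$ at each scale $q_i$, with associated quantities $z_i$, $g_i$, $P_i$, and $\Phi_i$. The next lemma uses the prices at scale $q_i$ to extend $I$. It also spreads the new vertices evenly with respect to the packing at scale $q_{i-1}$, which the boosting step will need.

For the second goal we bound upper tails by elementary symmetric polynomials, as in Schmidt, Siegel, and Srinivasan~\cite{SSS95}. Let $\sigma_j(a):=\sum_{|A|=j}\prod_{u\in A}a_u$.

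\begin{observation}\label{obs:symmetric}
Let $a$ be a vector with entries in $[0,1]$ and sum $t$. Then $\sigma_r(a)\le t^r$. If $t\ge r$, then $\sigma_r(a)\ge1$.
\end{observation}

\begin{proof}
The first bound follows by expanding $t^r$. For the second, let $0\le j<r$. Then
\[
(j+1)\,\sigma_{j+1}(a)=\sum_{|A|=j}\Bigl(\prod_{u\in A}a_u\Bigr)\sum_{v\notin A}a_v\ge(r-j)\,\sigma_j(a).
\]
Starting from $\sigma_0(a)=1$, induction gives $\sigma_j(a)\ge\binom rj$ for all $j\le r$.
\end{proof}

\begin{lemma}[Selection]\label{lem:select}
Let $y^{(0)},\dots,y^{(r)}$ be covering packings for $I$, and let $0\le i\le r$. Let $U\subseteq V\setminus I$ consist of at least $n/(8r)$ vertices, none of which is heavy at scale $q_i$. With one application of Lemma~\ref{lem:thinning}, we can find $S\subseteq U$ such that:
\begin{enumerate}[label=(S\arabic*)]
\item $|S|\ge\theta q_in/(32r)$;
\item $I\cup S$ is independent;
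\item if $i\ge1$, then $\sum_{u\in S\setminus Y}z_{i-1}(Y+u)\le r$ for every nonempty $Y\subseteq V\setminus I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta:=\theta q_i$, so that $2^{-4r}\le\delta\le\frac12$. We use the cost polynomial $Q:=Q_1+Q_2$, where
\[
Q_1:=4r\sum_{Y\subseteq U,\ |Y|\ge2}g_i(Y)\prod_{u\in Y}x_u,
\qquad
Q_2:=n\sum_{\text{faces }Y}\sigma_r\Bigl(\bigl(z_{i-1}(Y+u)\,x_u\bigr)_{u\in U\setminus Y}\Bigr).
\]
If $i=0$, we put $Q_2:=0$. Only faces contribute to $Q_1$, so $Q$ has degree at most $r$.

\paragraph{Expected cost.}
For $|Y|\ge2$ we have $\delta^{|Y|}\le\delta\theta q_i^{|Y|-1}$. By Lemma~\ref{lem:basic}(d) and $n\le8r|U|$,
\[
Q_1(\delta;U)\le4r\cdot\delta\theta\cdot5rn\le160r^3\theta\,\delta|U|=\frac{\delta|U|}{16}.
\]
Now let $i\ge1$ and fix a face $Y$. An edge containing $Y$ contains at most $r$ of the sets $Y+u$. Therefore
\[
\delta\sum_{u\in U\setminus Y}z_{i-1}(Y+u)\le\delta\cdot\frac{r\,z_{i-1}(Y)}{q_{i-1}}\le\theta r\le2^{-11}.
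\]
By Observation~\ref{obs:symmetric},
\[
Q_2(\delta;U)\le n\,2^r\,2^{-11r}\le\frac{2^{-4r}n}{128r}\le\frac{\delta|U|}{16}.
\]
Thus Lemma~\ref{lem:thinning} returns $S_0\subseteq U$ with
\begin{equation}\label{eq:S0}
|S_0|-Q_1(1;S_0)-Q_2(1;S_0)\ \ge\ \frac{\delta|U|}4\ >\ 0 .
\end{equation}

\paragraph{Deleting conflicts.}
For $u\in S_0$, let $c_u$ be the sum of $g_i(Y)$ over all $Y\subseteq S_0$ with $|Y|\ge2$ and $\min Y=u$. Define
\[
S:=\Bigl\{u\in S_0: c_u<\frac1{4r}\Bigr\}.
\]
At most $4r\sum_uc_u=Q_1(1;S_0)$ vertices are deleted. So \eqref{eq:S0} gives $|S|\ge\delta|U|/4$, which implies (S1).

\paragraph{Independence.}
Suppose that $e\setminus I\subseteq S$ for some edge $e$. The set $e\setminus I$ is nonempty, has at most $r$ vertices, and contains no heavy vertex at scale $q_i$. Hence
\[
P_i(e)\le\sum_{u\in e\setminus I}\bigl(g_i(u)+c_u\bigr)<r\Bigl(\frac1{4r}+\frac1{4r}\Bigr)=\frac12 .
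\]
This is impossible because $y^{(i)}$ is covering, so (S2) holds.

\paragraph{Even spreading.}
If (S3) failed for some $Y$, then $Y$ would be a face. Since loads are at most $1$ and $S\subseteq S_0$, Observation~\ref{obs:symmetric} would give $Q_2(1;S_0)\ge n\ge|S_0|$. This contradicts \eqref{eq:S0}.
\end{proof}

\subsection{Boosting}

The selected set can be very small when the scale is small. The next lemma makes up for this: the gain per selected vertex is inversely proportional to the scale.

\begin{lemma}[Boosting]\label{lem:boost}
Let $y$ be a packing for $I$ at scale $q$, and let $S\subseteq V\setminus I$ be such that $I':=I\cup S$ is independent. Assume that, with respect to $I$ and $y$:
\begin{enumerate}[label=(\roman*)]
\item every $u\in S$ is heavy, and the expensive edges through $u$ have total weight at most $\frac14$;
\item $\sum_{u\in S}z(Y+u)\le r$ for every nonempty $Y\subseteq V\setminus I'$.
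\end{enumerate}
Put $y'_e:=y_e$ if $e$ is expensive, and $y'_e:=(1+\gamma|e\cap S|/q)\,y_e$ otherwise. Then $y'$ is a packing for $I'$, and
\[
\Phi(I',y')\ \ge\ \Phi(I,y)+\frac{\alpha\gamma|S|}{q}.
\]
\end{lemma}

\begin{proof}
Unprimed quantities refer to $(I,y)$ and primed ones to $(I',y')$.

\paragraph{The remaining prices barely move.}
Let $\emptyset\neq Y\subseteq V\setminus I'$. By (ii),
\[
z'(Y)-z(Y)\le\frac{\gamma}{q^{|Y|}}\sum_{e\supseteq Y}|e\cap S|\,y_e=\gamma\sum_{u\in S}z(Y+u)\le\gamma r=\beta .
\]
If $z(Y)\le\frac14$, then $z'(Y)\le\frac12$. Otherwise $z'(Y)\le(1+4\beta)z(Y)$, and $(1+4\beta)^k\le\exp(\alpha/2)\le1+\alpha$. In both cases,
\begin{equation}\label{eq:smooth}
g'(Y)\le(1+\alpha)\,g(Y)+2^{-k}.
\end{equation}

\paragraph{Boosted edges are cheap.}
Suppose that $y'_e>y_e$. Then $P(e)\le1+\alpha$, and $e$ contains some $u\in S$. The term $g(u)\ge8\alpha$ is part of $P(e)$, but $\{u\}$ is not a subset of $e\setminus I'$. Summing \eqref{eq:smooth} over the nonempty subsets of $e\setminus I'$ gives
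\[
P'(e)\le(1+\alpha)\bigl(P(e)-g(u)\bigr)+2^{r-k}\le(1+\alpha)(1-7\alpha)+\alpha\le1-5\alpha .
\]
By Lemma~\ref{lem:basic}(b), $y$ is a packing for $I'$. By Lemma~\ref{lem:basic}(c), so is $y'$.

\paragraph{The gain.}
Each $u\in S$ has $z(u)>\frac12$ by Observation~\ref{obs:heavy}. By (i), the edges through $u$ that are not expensive have total weight at least $\frac14$. Hence $\sum_e(y'_e-y_e)\ge\gamma|S|/(4q)$. Lemma~\ref{lem:basic}(a) and (b) now give
\[
\Phi(I',y')\ge\Phi(I',y)+5\alpha\cdot\frac{\gamma|S|}{4q}\ge\Phi(I,y)+\frac{\alpha\gamma|S|}q .\qedhere
\]
\end{proof}

\subsection{Finishing}

\begin{proof}[Proof of Theorem~\ref{thm:halving}]
Start with $I=\emptyset$ and the packings of Observation~\ref{obs:initial}. While more than $n/2$ vertices are free, perform the following iteration.

\begin{enumerate}
\item Raise each of the $r+1$ packings until it is covering (Lemma~\ref{lem:raise}).
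\item If the expensive edges of some packing have total weight at least $n/(32r^2)$, lower that packing once (Lemma~\ref{lem:lower}) and end the iteration.
\item Otherwise, define the \emph{level} of a free vertex as the least $i$ such that it is not heavy at scale $q_i$. Take a most frequent level $i$, and let $U$ be the set of free vertices of that level. If $i\ge1$, remove from $U$ each vertex whose expensive edges in $y^{(i-1)}$ have total weight more than $\frac14$.
\item Select $S\subseteq U$ by Lemma~\ref{lem:select}. If $i\ge1$, boost $y^{(i-1)}$ by Lemma~\ref{lem:boost}. Replace $I$ by $I\cup S$.
\end{enumerate}

\paragraph{The lemmas apply.}
By Observation~\ref{obs:heavy}, every free vertex has a level in $\{0,\dots,r\}$. So the most frequent level has at least $n/(2(r+1))\ge n/(4r)$ vertices. Edges have at most $r$ vertices, and the test in Step 2 has failed. Thus Step 3 removes at most $4r\cdot n/(32r^2)=n/(8r)$ vertices. It follows that $|U|\ge n/(8r)$, as Lemma~\ref{lem:select} requires.

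If $i\ge1$, every vertex of level $i$ is heavy at scale $q_{i-1}$. Together with Step 3, this gives condition (i) of Lemma~\ref{lem:boost}. Condition (ii) follows from (S3). The new set $I$ is independent by (S2). The packings that are not boosted remain packings by Lemma~\ref{lem:basic}(b).

\paragraph{Number of iterations.}
Consider
\[
\Gamma:=|I|+\sum_{i=0}^r\Phi_i\bigl(I,y^{(i)}\bigr).
\]
We have $0\le\Gamma\le(r+2)n$ by Lemma~\ref{lem:basic}(d), and no step decreases any term of $\Gamma$. Each iteration is of one of three kinds.
\begin{itemize}
\item It ends in Step 2. Then some potential grows by at least $\alpha\beta n/(64r^2)=\Omega(n/r^5)$.
\item It selects at level $0$. Then $|I|$ grows by at least $\theta n/(32r)=\Omega(n/r^4)$.
\item It selects at level $i\ge1$. Then $\Phi_{i-1}$ grows by at least
\[
\frac{\alpha\gamma}{q_{i-1}}\cdot\frac{\theta q_in}{32r}=\frac{\alpha\gamma\theta n}{64r}=\Omega(n/r^8).
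\]
\end{itemize}
Hence there are $O(r^9)$ iterations. A weight is lowered at most once per iteration, so all weights stay above $\xi(1-\beta)^{O(r^9)}$. By Lemma~\ref{lem:raise}, the total number of raising steps is $\poly(r)$.

\paragraph{Arithmetic.}
All computations are exact. The number $1/\gamma=512r^3$ is an integer, and every update multiplies a weight by an integer multiple of $\gamma$. So for some $R=\poly(r)$, all weights are at all times integer multiples of $\xi\gamma^R$ in $(0,1]$. Loads, prices, and values of $Q$ are polynomials of degree $\poly(r)$ in the weights and the evaluation point. We can therefore store them as integers of $\poly(r)$ bits over common denominators. One arithmetic operation costs $\poly(r)$ work.

\paragraph{Work and depth.}
In each iteration, list the at most $\vol(H)$ pairs $(e,Y)$ with $\emptyset\ne Y\subseteq e\setminus I$. Grouping them by $Y$ gives all loads, and grouping them by $e$ gives all edge prices. The values $Q_1(x;W)$ and $c_u$ are sums over faces.

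For $Q_2$, the load of $Y+u$ is nonzero only if $Y+u$ is a face. We list the at most $r\vol(H)$ such pairs $(Y,u)$ and group them by $Y$. The term of $Y$ in $Q_2(x;W)$ is $nx^r$ times the coefficient of $X^r$ in
\[
\prod_{u\in W\setminus Y}\bigl(1+z_{i-1}(Y+u)\,X\bigr).
\]
We multiply the nontrivial factors along a balanced tree, discarding powers above $X^r$.

Thus every raising step, every evaluation of $Q$, and every other step takes $\tO(n+\vol(H))$ work and $\poly(\log N)$ depth. There are $\poly(r)$ of them.
\end{proof}

\section{Maximal Independent Set}\label{sec:mis}

\subsection{Definition and Results}

\begin{theorem}\label{thm:main}
Given a hypergraph of size $N$ as a list of edges, a deterministic COMMON CRCW PRAM algorithm computes an MIS in $O(N)$ work and $\poly(\log N)$ depth.
\end{theorem}

\begin{corollary}\label{cor:hitting}
Within the same bounds, given a set $T$ that meets every edge, we can find an inclusion-minimal subset of $T$ that meets every edge. Likewise, we can prune a set cover to an inclusion-minimal one, provided that each element lists the sets containing it.
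\end{corollary}

\begin{proof}
Compute an MIS $I$ of the hypergraph on $T$ with edges $e\cap T$, and return $T\setminus I$. For set cover, the sets play the role of vertices and the elements play the role of edges.
\end{proof}

\subsection{Nearly Linear Work}

The following lemma already places the problem in NC.

\begin{lemma}\label{lem:nearlinear}
There is an absolute constant $b$ such that an MIS of a hypergraph of size $s\le N$ can be computed deterministically in $O(s\,r^b)$ work and $\poly(\log N)$ depth.
\end{lemma}

\begin{proof}
If $H$ has no edges, return all vertices. Otherwise, compute $W$ by Lemma~\ref{lem:volume} and apply Theorem~\ref{thm:halving} to $H[W]$. The resulting set $I\subseteq W$ is independent in $H$. A vertex that is blocked in $H[W]$ is also blocked in $H$, so at least $|W|/2\ge n/16$ vertices are not free in $H$. Continue on the residual hypergraph of Observation~\ref{obs:residual}. There are $O(\log N)$ such phases. Each takes $\tO(s)$ work, since $\vol(H[W])\le16s$, and $\poly(\log N)$ depth.
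\end{proof}

\subsection{A Coloring with Small Tops}

\paragraph{Overview.}
Given an ordered coloring of the vertices, let $\tp(e)$ be the set of vertices of $e$ that have the largest color occurring in $e$. If we process the colors in increasing order, then $e$ matters only when we reach $\tp(e)$. An edge with $|\tp(e)|=1$ is trivial to handle at that point. We seek a coloring for which the other tops have small total size. For graphs, this is the sparse partition of~\cite{HM26}.

We need a linear-work cut. The method is due to Luby~\cite{Lub93} and Han~\cite{Han95}, in the form given in \cite[Section 3]{HM26}. We recall the short proof because we use the linear form of the cut. For a word $a$, let $\chi_a(v)$ be the parity of the bitwise AND of $a$ and $v$.

\begin{lemma}[Linear cut]\label{lem:cut}
Given a list of $\ell\le N$ pairs of distinct vertices, we can find a word $a$ such that $\chi_a(u)\ne\chi_a(v)$ for at least half of the pairs $\{u,v\}$. After a one-time preprocessing of $O(N)$ work, this takes $O(\ell+\log N)$ work. Both parts have $\poly(\log N)$ depth.
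\end{lemma}

\begin{proof}
By repeated doubling, tabulate the parity and the most significant set bit of all words with $\lceil\log_2N\rceil$ bits. Group the pairs by the most significant set bit $j$ of $u\oplus v$. Fix the bits $a_0,a_1,\dots$ in this order. For a pair in group $j$, the value $\chi_a(u)\oplus\chi_a(v)$ is the XOR of $a_j$ and a bit determined by $a_0,\dots,a_{j-1}$. One table lookup gives that bit. Choose $a_j$ so that at least half of group $j$ is separated. Each pair is examined for one value of $j$.
\end{proof}

\begin{lemma}[Small tops]\label{lem:tops}
Let $2\le\Lambda\le\poly(\log N)$. In $O(N)$ work and $\poly(\log N)$ depth, we can color the vertices with $O(\Lambda^3)$ ordered colors so that
\[
\sum_{e:\ |\tp(e)|\ge2}|\tp(e)|\le\frac{2N}\Lambda .
\]
\end{lemma}

\begin{proof}
Let $t:=\lceil\log_{4/3}\Lambda\rceil$. We choose words $a^{(1)},\dots,a^{(t)}$ and give $v$ the color
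\[
\bigl(\chi_{a^{(1)}}(v),\dots,\chi_{a^{(t)}}(v)\bigr).
\]
Colors are ordered lexicographically, and there are $2^t=O(\Lambda^3)$ of them. Let $e_j$ consist of the vertices of $e$ whose first $j$ color bits are largest. Thus $e_0=e$ and $e_t=\tp(e)$. Put $X_j:=\sum_e(|e_j|-1)$.

In round $j$, form $\lfloor|e_{j-1}|/2\rfloor$ disjoint pairs inside each $e_{j-1}$. This gives at least $X_{j-1}/2$ pairs in total. Choose $a^{(j)}$ by Lemma~\ref{lem:cut}. In every separated pair, the vertex with bit $0$ does not belong to $e_j$. Hence $X_j\le\frac34X_{j-1}$, and $X_t\le N/\Lambda$. The claimed inequality follows because $h\le2(h-1)$ for $h\ge2$.

We store only the sets $e_j$ with at least two vertices. Their total size is at most $2X_j$, so all rounds together take $O(\sum_jX_j+t\log N)=O(N)$ work. Finally, the color is an $\mathbb F_2$-linear function of the identifier: for $v<2^h$, the color of $v+2^h$ is the XOR of the colors of $v$ and $2^h$. So repeated doubling computes all colors in $O(N)$ work.
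\end{proof}

\subsection{Wrap Up}\label{subsec:wrap}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:tops} with $\Lambda=r^b$, where $b\ge1$ is the constant of Lemma~\ref{lem:nearlinear}. Let $V_c$ be the set of vertices of color $c$, and let $E_c$ be the set of edges whose largest color is $c$. Sorting with small keys produces all these lists in $O(N)$ work.

Start with $I=\emptyset$ and process the colors $c$ in increasing order.
\begin{enumerate}
\item Call $e\in E_c$ \emph{live} if $e\setminus\tp(e)\subseteq I$. Let $B_c$ be the set of vertices $v$ such that $\tp(e)=\{v\}$ for some live edge $e$.
\item Let $H_c$ have the edges $\tp(e)$ for which $e$ is live and $\tp(e)\cap B_c=\emptyset$. Its vertex set $A_c$ is the union of these edges. Compute an MIS $I_c$ of $H_c$ by Lemma~\ref{lem:nearlinear}.
\item Add $I_c$ and $V_c\setminus(A_c\cup B_c)$ to $I$.
\end{enumerate}

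\paragraph{Correctness.}
Suppose that an edge $e\in E_c$ is contained in the final set $I$. Then $e$ was live and $\tp(e)$ avoids $B_c$. So $\tp(e)$ is an edge of $H_c$ contained in $I\cap A_c=I_c$, a contradiction. Next, let $v\in V_c\setminus I$. Then $v\in B_c$ or $v\in A_c\setminus I_c$. In both cases some live edge $e$ has $e\setminus I=\{v\}$. Hence $I$ is an MIS.

\paragraph{Work and depth.}
Outside the calls to Lemma~\ref{lem:nearlinear}, each vertex and each edge is scanned a constant number of times. The sets $A_c$ and $B_c$ are marked by concurrent writes of a common value. Every edge of $H_c$ has at least two vertices, so the hypergraphs $H_c$ have total size at most $4N/\Lambda$. The calls therefore cost $O(Nr^b/\Lambda)=O(N)$ work. There are $\poly(\log N)$ colors, and each takes $\poly(\log N)$ depth.
\end{proof}

\section{Distributed Maximal Independent Set}

\subsection{Definition and Results}

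The communication network is the incidence graph of $H$. It has a node for every vertex and every edge, and a link between $v$ and $e$ whenever $v\in e$. Nodes have distinct identifiers, and they know a number $N$ that bounds both the identifiers and the size of $H$. In a round of the CONGEST model, each link carries $O(\log N)$ bits.

\begin{theorem}\label{thm:congest}
In this model, a deterministic algorithm computes an MIS of $H$ in $\poly(\log N)$ rounds, with each vertex learning whether it belongs to the set.
\end{theorem}

We use the network decomposition of Rozho\v{n} and Ghaffari for a constant power of the network.

\begin{theorem}[{\cite[Section 2.2]{RG20}}]\label{thm:RG}
In $\poly(\log N)$ rounds of the CONGEST model, one can deterministically partition the nodes into clusters and color the clusters with $O(\log N)$ colors, so that distinct clusters of the same color are at distance more than $2$. Each cluster has a Steiner tree of radius $\poly(\log N)$ that contains its nodes, and each link lies in $\poly(\log N)$ of these trees.
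\end{theorem}

\subsection{Simulating the Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:congest}]
Color the vertices by Theorem~\ref{thm:RG}, and run Steps 1--3 of Section~\ref{subsec:wrap}. Their correctness holds for any ordered coloring. Apart from the MIS computation on $H_c$, they take $O(1)$ rounds per color. Two vertices of an edge are at distance $2$, so every $\tp(e)$ lies within one cluster. Thus $H_c$ is a disjoint union of hypergraphs, one for each cluster of color $c$. We run Lemma~\ref{lem:nearlinear} separately in each of these clusters, all at the same time.

Two operations take $\poly(\log N)$ rounds. The first is to exchange $\poly(r)$ bits between each edge and each of its vertices. The second is to add up $\poly(r)$-bit numbers held by the vertices of a cluster and announce the sum, using the Steiner tree. An edge contributes to such a sum through one of its vertices. It suffices to implement Lemma~\ref{lem:nearlinear} with $\poly(r)$ such operations.

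In Lemma~\ref{lem:thinning}, each vertex computes its membership in $W_{a,c}$ from its identifier. So only $|W_{a,c}|$ and the values of $Q$ need communication. In Lemma~\ref{lem:volume}, each edge computes its own term of $Q$ from one bit per vertex. Residual hypergraphs are also formed by exchanging single bits.

In Theorem~\ref{thm:halving}, edges have at most $r$ vertices. Each edge stores its $r+1$ weights. It sends each of its vertices these weights, its vertex list, and the current membership of the listed vertices in $I$, $U$, and the sampled sets. A vertex $v$ can then compute $z_i(Y)$, $g_i(Y)$, and $z_i(Y+u)$ for every face $Y\ni v$, since all edges that contribute to these numbers contain $v$.

Make $\min Y$ responsible for the face $Y$. An edge $e$ learns $P_i(e)$ by receiving, from each $v\in e\setminus I$, the total price of the subsets of $e\setminus I$ for which $v$ is responsible. Each vertex $u$ computes $c_u$, as well as the terms of $Q_1$ and $Q_2$ that belong to its faces. The values of $Q$, the weight of the expensive edges, the sizes of the levels, and the termination tests are then sums over the cluster. This covers every step of the algorithm.
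\end{proof}

\end{document}
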